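\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thmm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand\E{\mathcal E}
\newcommand\cD{\mathcal D}
\newcommand\cC{\mathcal C}
\newcommand\cG{\mathcal G}
\newcommand\cM{\mathcal M}
\newcommand\bb{\mathsf b}
\newcommand\bZ{\mathbb Z}
\newcommand\bR{\mathbb R}
\newcommand\bE{\mathbb E}
\newcommand\ve{\varepsilon}
\newcommand\av[1]{\langle #1\rangle}

\begin{document}
\title[Local limit theorem]{A Local Limit Theorem for Energy Ginzburg-Landau Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study, in any dimension, the conservative diffusions that govern the energies of weakly coupled systems. For a class of degenerate non-gradient coefficients, which contains the nondegenerate couplings of geodesic flows of Dolgopyat and Liverani, we prove that equilibrium correlations are asymptotic to the heat kernel site by site, together with their discrete derivatives of every order, and that they obey Gaussian upper bounds. After a local injection of energy, Fourier's law holds asymptotically bond by bond. No spectral gap is assumed.
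\end{abstract}
\maketitle

\section{Introduction}

The heat equation predicts where energy goes when it is deposited in a small region of a conductor: at a late time $t$, the amount found at $x$ is given by a Gaussian of width $\sqrt t$. Scaling limits usually confirm this only after an average over macroscopically many sites. They leave open the possibility that the profile oscillates on the scale of the lattice, or that a slowly decaying peak remains at the origin.

We consider this question for the energy diffusions obtained by a weak coupling limit from noisy oscillators \cite{LO} and from geodesic flows in negative curvature \cite{DL}. Liverani, Olla and Sasada \cite{LOS} proved, in dimension one, that their energy correlations converge to the heat kernel when tested against smooth functions. They follow Varadhan's method \cite{Va} and need two conditions: a spectral gap of order $\ell^{-2}$ on intervals of length $\ell$, and a coefficient comparable to a product of one-site functions. The coefficient of \cite{DL} was left as an open case.

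We prove here a pointwise version of that theorem, with neither condition. It holds in every dimension, for all local observables in $L^4$, and for discrete derivatives of all orders, with Gaussian bounds. For the coefficient of \cite{DL} the product condition is false, and in dimension $d\ge5$ so is the gap bound (see Section \ref{sec:results}).

The closest earlier results concern the variance of an evolved local function. Its decay as $t^{-d/2}$ is due to Bertini and Zegarlinski \cite{BZ} for symmetric exclusion, and to Janvresse, Landim, Quastel and Yau \cite{JLQY}, with the exact constant, for zero-range processes. Upper bounds with a logarithmic or small polynomial loss are in \cite{LY} for Ginzburg-Landau models with nearly Gaussian potential, and in \cite{CCR} for Kawasaki dynamics. Gu and Yang \cite{GY} found the exact constant, with a polynomial remainder, for non-gradient exclusion with uniformly elliptic rates. See also \cite{GMN} for quantitative equilibrium fluctuations of uniformly elliptic particle systems. The coefficients considered here vanish at zero energy and may become arbitrarily slow at high energy.

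The main point is to show that high frequencies disappear. We realize a translation as a product of local permutations and bound each of them by the Dirichlet form. This needs a Poincar\'e inequality for permutations with no logarithmic loss, which we obtain by transporting large energies in small packets. The same inequality, together with a reflection, replaces the spectral gap in the study of closed forms. From \cite{JLQY} we borrow the spatial cutoff and the idea of comparing an evolved function with its translates. We do not obtain a rate of convergence. Our assumptions are explicit bounds on the coefficients, and we do not claim that they cover every coefficient allowed by the abstract conditions of \cite{LOS}.

\section{The dynamics}

A configuration is $\E=(\E_x)\in(0,\infty)^{\bZ^d}$. Set $\partial_{x,y}=\partial_{\E_y}-\partial_{\E_x}$. For a nearest neighbour bond $\bb=(x,y)$ we write $\partial_\bb=\partial_{x,y}$ and $\gamma_\bb=\gamma(\E_x,\E_y)$. Sums over bonds count each bond once. The formal generator is
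\[
L=\sum_\bb e^{\mathcal U}\partial_\bb\, e^{-\mathcal U}\gamma_\bb^2\,\partial_\bb,\qquad \mathcal U=\sum_xU(\E_x).
\]
Fix $\beta>0$. Let $\mu$ be the product measure with one-site density $\nu(a)\propto e^{-U(a)-\beta a}$. We write $\av{\cdot}$ and $\av{\cdot\,;\cdot}$ for its mean and covariance, $\|\cdot\|_r$ for the norm of $L^r(\mu)$, $\|\cdot\|=\|\cdot\|_2$, and $\bar e=\av{\E_0}$, $\chi=\av{\E_0;\E_0}$. Let $\cC$ be the space of Lipschitz functions of finitely many energies. For $u\in\cC$ and a set $B$ of bonds, put
\[
\|\xi\|_\bb^2=\av{\gamma_\bb^2|\xi|^2},\qquad \cD_B(u)=\sum_{\bb\in B}\|\partial_\bb u\|_\bb^2 ,
\]
and let $\cD$ be the sum over all bonds. An integration by parts shows that $\cD$ is closable. Its closure defines the equilibrium dynamics, a symmetric Markov semigroup $P_t=e^{tL}$. This semigroup contracts every $L^r$, commutes with the shifts $\tau_x$ (normalized by $\tau_x\E_0=\E_x$), and satisfies $\cD(P_tu)\le\|u\|^2/t$.

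Let $\Lambda_\ell=\{|x|_\infty\le\ell\}$, and let $A_\Lambda$ be the conditional expectation given the energies in $\Lambda$. If $\bb\subset\Lambda$, then $A_\Lambda$ commutes with $\partial_\bb$ and is an orthogonal projection for $\|\cdot\|_\bb$. Permutations of the sites act on functions by relabelling the energies, and $\sigma_{x,y}$ denotes a transposition.

With the formal sum $\Gamma_f=\sum_x\tau_xf$, the conductivity and the diffusivity are
\begin{equation}\label{eq:kappa}
\kappa=\inf_{f\in\cC}\sum_{i=1}^d\big\|1_{i=1}+\partial_{0,e_i}\Gamma_f\big\|_{(0,e_i)}^2,\qquad D=\kappa/\chi .
\end{equation}
Since $\av{\partial_{0,e_1}\Gamma_f}=0$, we have $\av{\gamma_\bb^{-2}}^{-1}\le\kappa\le\av{\gamma_\bb^2}$. Let
\[
p_t(x)=(4\pi Dt)^{-d/2}e^{-|x|^2/4Dt}
\]
be the kernel of $e^{tD\Delta}$. (The Gaussian in \cite{LOS} is written for $\frac12D\Delta$.)

\section{Equilibrium correlations}\label{sec:results}

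For local functions $f,g$ define
\[
S_{f,g}(x,t)=\av{\tau_xf\,;P_tg},\qquad \av f'=\chi^{-1}\sum_x\av{f;\E_x}.
\]
Thus $\av f'$ is the derivative of $\av f$ with respect to the mean energy, and $\av{\E_0}'=1$. Let $\nabla_jh(x)=h(x+e_j)-h(x)$. Both theorems are stated under assumptions (A1) and (A2) below.

\begin{thmm}\label{thm:1}
Let $d\ge1$, let $f,g\in L^4(\mu)$ be local, and let $\alpha$ be a multi-index. Then
\begin{equation}\label{eq:llt}
\lim_{t\to\infty}t^{\frac{d+|\alpha|}2}\sup_{x\in\bZ^d}\Big|\nabla^\alpha\big(S_{f,g}(\cdot,t)-\chi\av f'\av g'\,p_t\big)(x)\Big|=0 .
\end{equation}
Moreover there are $C,c>0$ such that, for all $x$ and all $t\ge1$,
\begin{equation}\label{eq:gauss}
|\nabla^\alpha S_{f,g}(x,t)|\le Ct^{-\frac{d+|\alpha|}2}\exp\big(-c\min\{|x|^2/t,|x|\}\big).
\end{equation}
\end{thmm}

In particular
\[
\operatorname{Var}(P_tf)=\chi(\av f')^2(8\pi Dt)^{-d/2}+o(t^{-d/2}).
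\]
By dominated convergence, $S_{\E_0,\E_0}(\cdot,t)-\chi p_t\to0$ in $\ell^1(\bZ^d)$, and all rescaled moments converge. For instance $\sum_x|x|^2S_{\E_0,\E_0}(x,t)\sim2d\kappa t$.

Now start the process from $g\mu$, where $g\in L^4(\mu)$ is a local probability density, not necessarily close to $1$. The mean energy and the mean current are
\[
E(x,t)=\av{\E_xP_tg},\qquad J_j(x,t)=-\av{\gamma^2_{x,x+e_j}\partial_{x,x+e_j}P_tg}.
\]
They satisfy $\partial_tE(x,t)=\sum_j\big(J_j(x-e_j,t)-J_j(x,t)\big)$.

\begin{thmm}\label{thm:2}
Let $Q=\sum_x(E(x,0)-\bar e)$ be the injected energy. For each $M$, uniformly in $|x|\le M\sqrt t$,
\[
E(x,t)=\bar e+Q\,p_t(x)+o(t^{-\frac d2}),\qquad J_j(x,t)=-D\,\nabla_jE(x,t)+o(t^{-\frac{d+1}2}).
\]
\end{thmm}

The assumptions are the following.
\begin{itemize}
\item[(A1)] $U\in C^1(0,\infty)$ and, for some $\delta>1$,
\[
|U(a)+(\delta-1)\log a|\le C,\qquad |U'(a)|\le C(1+a^{-1}).
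\]
\item[(A2)] $\gamma$ is continuous on $(0,\infty)^2$ and symmetric, and for some $q\ge0$,
\[
\gamma^2(a,b)\ge \frac{c\,ab}{(1+a+b)^{q}},\qquad \int\gamma^2(a,b)\nu(b)\,db\le \frac{Ca}{(1+a)^{q}} .
\]
\end{itemize}
They imply $\av{\gamma_\bb^{\pm2}}<\infty$, so $0<D<\infty$. Constants may depend on $d,\beta,U,\gamma$ and on the observables.

In \cite{LO} one has $\delta=2$ and $\gamma^2=abG(a,b)$ with $G$ smooth and positive, so (A2) only restricts $G$ at infinity. The case $q=0$ contains every $\gamma^2\asymp ab$.

In \cite{DL}, for manifolds of dimension $n\ge3$, one has $e^{-U(a)}=a^{n/2-1}$ and $\gamma^2=abG(a,b)$. The function $G$ is continuous and positive on the axes away from the origin \cite[Theorem 1]{DL}. It is homogeneous of degree $-3/2$, as one sees by rescaling time in the Green-Kubo integral that defines it. We call the coupling nondegenerate if $G$ has no zeros. In that case
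\[
\gamma^2(a,b)\asymp ab\,(a+b)^{-3/2},
\]
and (A1), (A2) hold with $\delta=n/2$, $q=3/2$.

This coefficient is not comparable to a product, since $\gamma(a,a)\gamma(1,1)/\gamma^2(a,1)\to\infty$ as $a\to\infty$. To test the gap, condition $\Lambda_\ell$ to have total energy $N=|\Lambda_\ell|$, and take $u=\psi(\E_0-N/2)$ with $\psi$ a fixed bump function. The density of $\E_0$ is proportional to $a^{\delta-1}(N-a)^{\delta(N-1)-1}$, so it varies by a bounded factor on the support of $u$. This support has probability $O(1/N)$. On it, the conditional mean of $\gamma^2_{0,y}$ given $\E_0$ is at most $CN^{-1/2}$. Hence the gap is at most $C\ell^{-d/2}$, which is $o(\ell^{-2})$ for $d\ge5$.

The lower bound in (A2) cannot be replaced by $\av{\gamma_\bb^{-2}}<\infty$, because hot sites can act as traps (compare \cite{BBHK} for random conductances). Let $d\ge3$ and $\gamma^2=ab\,e^{-\lambda(a+b)}$ with $2\beta/d<\lambda<\beta$, so that $\av{\gamma_\bb^{\pm2}}<\infty$. Take $u=\psi(\E_0-R)$, with $0\le\psi\le1$ a bump function supported in $[0,1]$. Then $\cD(u)\le CRe^{-\lambda R}\|u\|^2$, so $\av{uP_tu}\ge\frac12\|u\|^2$ at time $t=ce^{\lambda R}/R$. Since $\E_0\ge Ru$, $P_tu\ge0$ and $\av u\le C\|u\|^2$, we get $\av{\E_0;P_tu}\ge\|u\|^2$ for large $R$. Thus $\operatorname{Var}(P_t\E_0)\ge\|u\|^2=t^{-\beta/\lambda+o(1)}$, and Theorem \ref{thm:1} fails.

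\section{From averages to pointwise estimates}

We deduce the theorems from four propositions, which are proved in the later sections. From now on the observables $f,g$ are centered; this changes neither $S_{f,g}$ nor $J_j$.

\begin{prop}\label{prop:speed}
If $u\in L^2$ depends only on the sites with $x_1\le0$, then for $t>0$ and integer $R\ge0$,
\[
\|(1-A_{\{x_1\le R\}})P_tu\|^2\le e^{-c\min\{R^2/t,R\}}\|u\|^2 .
\]
\end{prop}

The same holds for every coordinate half-space. It follows that $S_{f,g}(\cdot,t)$ is summable. Its Fourier transform $\hat S_{f,g}(k,t)=\sum_xe^{-ik\cdot x}S_{f,g}(x,t)$ is the cross spectral density of the stationary fields $\tau_xP_{t/2}f$ and $\tau_xP_{t/2}g$. Hence $\hat S_{f,f}\ge0$ and $|\hat S_{f,g}|^2\le\hat S_{f,f}\hat S_{g,g}$.

\begin{prop}\label{prop:high}
There is $\theta>0$ such that, for local $f\in L^4$, $t\ge1$ and $k\in[-\pi,\pi]^d$,
\[
t^{d/2}\int_{|k'-k|_\infty\le t^{-1/2}}\hat S_{f,f}(k',t)\,dk'\le C\exp\big(-(|k|_\infty\sqrt t)^\theta\big).
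\]
\end{prop}

A stretched exponential is what fluctuating hydrodynamics predicts at fixed $k\neq0$ \cite{De}. We do not optimize $\theta$.

For $\phi\in C_c^\infty(\bR^d)$ let $Y^f_\ve(\phi)=\ve^{d/2}\sum_x\phi(\ve x)\tau_xf$. We write $Y_\ve$ when $f=\E_0-\bar e$.

\begin{prop}\label{prop:fourier}
Suppose that $\|V_\ve\|+\ve^{-2}\|LV_\ve\|\le C$. For $w\in C_c^\infty(\bR^d)$ and each $j$,
\[
\ve^{\frac d2-1}\sum_xw(\ve x)\Big(\av{\gamma_{x,x+e_j}^2\partial_{x,x+e_j}V_\ve}-D\av{(\E_{x+e_j}-\E_x)V_\ve}\Big)\mathop{\longrightarrow}_{\ve\to0}0 .
\]
\end{prop}

\begin{prop}\label{prop:weak}
For local $f,g\in L^2$ and $\phi,\psi\in C_c^\infty(\bR^d)$,
\[
\lim_{\ve\to0}\av{Y^f_\ve(\phi)\,P_{\ve^{-2}}Y^g_\ve(\psi)}=\chi\av f'\av g'\iint\phi(y)\psi(y')p_1(y-y')\,dy\,dy' .
\]
\end{prop}

For $d=1$ and the energy as observable, Proposition \ref{prop:weak} is the conclusion of the theorem of \cite{LOS}.

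\begin{proof}[Proof of Theorem \ref{thm:1}]
Cover $[-\pi,\pi]^d$ by cubes of side $t^{-1/2}$. Proposition \ref{prop:high}, with the Schwarz inequality on each cube when $r=\frac12$, gives
\begin{equation}\label{eq:mom}
\int_{[-\pi,\pi]^d}|k|^N\hat S_{f,f}(k,t)^r\,dk\le C_Nt^{-(d+N)/2},\qquad r\in\{\tfrac12,1\},\ N\ge0 .
\end{equation}
Write $S=S_{f,g}(\cdot,t)$. By Fourier inversion,
\begin{equation}\label{eq:sup}
\sup_x|\nabla^\alpha S(x)|\le C_\alpha t^{-(d+|\alpha|)/2}.
\end{equation}

Put $\Psi(x)=\min\{|x|^2/t,|x|\}$. For an integer $0\le r\le\sqrt t$, let $u=\sum_{z\in\Lambda_r}\tau_zg$ and $u'=\sum_{z\in\Lambda_r}\tau_{x+z}f$. Then
\[
|\av{u'P_tu}|\le C|\Lambda_r|e^{-c\Psi(x)} .
\]
For $|x|\le C_0\sqrt t$ this is the Schwarz inequality. For larger $x$, with $C_0$ large, the supports of $u$ and $u'$ are separated by $|x|_\infty/2$ in some coordinate, and Proposition \ref{prop:speed} applies. Now $|\Lambda_r|^{-2}\av{u'P_tu}$ is an average of $S$ over $x+\Lambda_{2r}$. So \eqref{eq:sup} gives
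\[
|S(x)|\le C(r+1)^{-d}e^{-c\Psi(x)}+Crt^{-(d+1)/2}.
\]
The choice $r=\lfloor\sqrt t\,e^{-c\Psi(x)/(d+1)}\rfloor$ proves \eqref{eq:gauss} for $\alpha=0$.

We continue by induction on $|\alpha|$, applying to $h=\nabla^\alpha S$ the inequality
\[
|\nabla_jh(x)|\le\frac2{r+1}\max_{|y-x|\le r+1}|h(y)|+r\sup|\nabla_j^2h| .
\]
For $r\le\sqrt t$, the points $y$ in the maximum satisfy $\Psi(y)\ge\Psi(x)/4-C$. If $c$ is the constant obtained for $\alpha$, then \eqref{eq:sup} and the choice $r=\lfloor\sqrt t\,e^{-c\Psi(x)/8}\rfloor$ give \eqref{eq:gauss} for $\alpha+e_j$.

Finally, let $\ve=t^{-1/2}$, and consider $y\mapsto\ve^{-d}S(y/\ve)$ on $\ve\bZ^d$. By \eqref{eq:sup}, its difference quotients of each order are bounded. Along subsequences, it therefore converges locally uniformly to a smooth function, and its difference quotients converge to the derivatives of that function. Proposition \ref{prop:weak} identifies the limit as $\chi\av f'\av g'p_1$. By \eqref{eq:gauss}, the convergence is uniform in $y$.
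\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The first statement is \eqref{eq:llt} with $f=\E_0$, since $Q=\chi\av g'$. For the second, let $\phi$ be finitely supported on $\bZ^d$, and let $u=\sum_z\phi(z)\tau_zg$. Then
\[
\sum_x|(\phi*J_j)(x,t)|^2\le\av{\gamma_\bb^2}\,\cD(P_tu)\le Ct^{-1}\|P_{t/2}u\|^2 .
\]
As $\phi$ is arbitrary, Plancherel's identity gives $|\hat J_j(k,t)|^2\le Ct^{-1}\hat S_{g,g}(k,t)$ for almost every $k$. By \eqref{eq:mom} and \eqref{eq:sup}, the functions $y\mapsto\ve^{-d-1}(J_j+D\nabla_jE)(y/\ve,\ve^{-2})$ are bounded and equi-Lipschitz. Let $\Xi$ be a locally uniform limit point. Proposition \ref{prop:fourier}, applied to $V_\ve=P_{\ve^{-2}}Y_\ve^g(\psi)$, gives $\iint w(y)\psi(y')\Xi(y-y')\,dy\,dy'=0$ for all $w,\psi$. Hence $\Xi=0$.
\end{proof}

\section{Estimates on two sites}

For $\bb=(x,y)$ put $W_\bb=(1+\E_x+\E_y)^q$. Let $\bE_\bb$ be the conditional expectation given $\E_x+\E_y$ and all the other energies.

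\begin{lem}
For $u\in\cC$,
\begin{align}
\av{W_\bb^{-1}(u-\bE_\bb u)^2}&\le C\cD_\bb(u),\label{eq:P2}\\
\av{W_\bb^{-1}\E_x\E_y^{-1}u^2}&\le C\cD_\bb(u)+C\av{W_\bb^{-1}u^2}.\label{eq:hardy}
\end{align}
\end{lem}

\begin{proof}
Under $\bE_\bb$, regard $u$ as a function $v$ of $z=\E_y/(\E_x+\E_y)$. By (A1), the density of $z$ is comparable to $(z(1-z))^{\delta-1}$, uniformly in the conditioning. By (A2), $\gamma_\bb^2(\partial_\bb u)^2\ge cW_\bb^{-1}z(1-z)v'^2$. So \eqref{eq:P2} follows from the classical Poincar\'e inequality for the Beta law (the gap of the Jacobi operator). For \eqref{eq:hardy}, integrate by parts:
\[
(\delta-1)\int_0^1z^{\delta-2}(1-z)^\delta v^2=\int_0^1z^{\delta-1}\big(\delta(1-z)^{\delta-1}v^2-2(1-z)^\delta vv'\big).
\]
The last term is at most $2\big(\int z^{\delta-2}(1-z)^\delta v^2\big)^{1/2}\big(\int z^\delta(1-z)^\delta v'^2\big)^{1/2}$, and the first factor is absorbed on the left.
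\end{proof}

\begin{lem}\label{lem:bdry}
Let $\Lambda$ be a box or a coordinate half-space, and let $\partial\Lambda$ be the set of bonds leaving it. If $\Lambda^+$ contains $\Lambda$ and its neighbours, then for $u\in\cC$,
\[
\cD_{\partial\Lambda}(A_\Lambda u)\le C\cD_{\partial\Lambda}(u)+C\|A_{\Lambda^+}u-A_\Lambda u\|^2 .
\]
\end{lem}

\begin{proof}
First let $u$ depend only on $a=\E_x$ and $b=\E_y$, where $\bb=(x,y)$, and put $\bar u(a)=\int u(a,b)\nu(b)\,db$. We claim that
\begin{equation}\label{eq:two}
\cD_\bb(\bar u)\le C\cD_\bb(u)+C\|u-\bar u\|^2 .
\end{equation}
Let $w(a)=a(1+a)^{-q}$ and $N=\int w\,\bar u'^2\nu<\infty$. By (A2), $\cD_\bb(\bar u)\le CN$. Since $\nu(0+)=0$,
\[
\bar u'(a)=-\int\partial_\bb u\;\nu(b)\,db-\int u\,\nu'(b)\,db .
\]
The first integral contributes at most $C\cD_\bb(u)$ to $N$, by the Schwarz inequality and the bound $\int\gamma^{-2}(a,b)\nu(b)\,db\le C/w(a)$. For the second, use $|\nu'(b)|\le C(1+b^{-1})\nu(b)$ and $\delta>1$. They show that its square is at most $C\int u^2b^{-1}(1+b)^{-q}\nu(b)\,db$. As $w(a)(1+b)^{-q}\le aW_\bb^{-1}$, \eqref{eq:hardy} gives
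\begin{equation}\label{eq:N}
N\le C\cD_\bb(u)+C\|u-\bar u\|^2+C\int(1+a)^{-q}\bar u^2\nu .
\end{equation}

We next absorb the contribution of large $a$. On $[1,\infty)$ we have $\int_a^\infty w\nu\le Cw(a)\nu(a)$. An integration by parts then gives $\int_1^\infty v^2w\nu\le C\int_1^\infty v'^2w\nu$ for Lipschitz $v$ with $v(1)=0$. Apply this to $\bar u$ multiplied by a cutoff. For $R\ge2$ we get
\[
\int_R^\infty(1+a)^{-q}\bar u^2\nu\le\frac CR\Big(N+\int_1^2\bar u^2\nu\Big).
\]
For a fixed large $R$, the last integral in \eqref{eq:N} can therefore be replaced by $\int_0^R\bar u^2\nu$.

Adding a constant to $u$, we may assume that $\int_0^R\bar u\,\nu=0$. Write
\[
\bar u(a)-\bar u(b)=[\bar u(a)-u(a,b)]+[u(a,b)-u(b,a)]+[u(b,a)-\bar u(b)] .
\]
Square this, integrate over $a,b\le R$, and use \eqref{eq:P2} for the middle term. This gives $\int_0^R\bar u^2\nu\le C\cD_\bb(u)+C\|u-\bar u\|^2$, and \eqref{eq:two} follows.

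In general, for $(x,y)\in\partial\Lambda$ with $y\notin\Lambda$, apply \eqref{eq:two} to $A_{\Lambda\cup\{y\}}u$ with the other energies frozen. Each $y$ occurs in only one such bond. The functions $A_{\Lambda\cup\{y\}}u-A_\Lambda u$ are projections of $A_{\Lambda^+}u-A_\Lambda u$ on mutually orthogonal subspaces. We conclude by Bessel's inequality.
\end{proof}

\section{Speed of propagation}

We prove Proposition \ref{prop:speed} with the exponential weights of \cite{Da}, in the martingale form introduced in \cite{JLQY}. Let $A_r=A_{\{x_1\le r\}}$, and let $B_r$ be the set of bonds leaving this half-space. By Lemma \ref{lem:bdry}, $A_r$ is bounded on the domain of $\cD$, and the lemma extends to that domain. For $\lambda>0$ put $w_r=e^{\lambda r}$ and
\[
Z=1+\sum_{r=0}^{R-1}(w_{r+1}-w_r)(1-A_r).
\]
Then
\[
\av{vZv}\ge\sum_{r=0}^{R-1}w_{r+1}\|(A_{r+1}-A_r)v\|^2+w_R\|(1-A_R)v\|^2 .
\]
The bilinear form $\cD_\bb(v,(1-A_r)v)$ is nonnegative if $\bb$ lies inside the half-space, and equals $\cD_\bb(v)$ if $\bb$ lies outside. Summing over bonds, and using $w_{r+1}-w_r\le\lambda w_{r+1}$, we get
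\begin{align*}
\cD(v,Zv)&\ge\sum_{r=0}^{R-1}w_{r+1}\big(\cD_{B_r}(v)-\lambda|\cD_{B_r}(v,A_rv)|\big)\\
&\ge\tfrac12\sum_{r=0}^{R-1}w_{r+1}\big(\cD_{B_r}(v)-\lambda^2\cD_{B_r}(A_rv)\big).
\end{align*}
By Lemma \ref{lem:bdry}, this is at least $-C\lambda^2\av{vZv}$ if $\lambda\le\lambda_0$, for some $\lambda_0>0$. For $v=P_tu$ we have $\frac d{dt}\av{vZv}=-2\cD(v,Zv)$, and $Zu=u$. Gronwall's lemma gives
\[
\|(1-A_R)P_tu\|^2\le e^{-\lambda R+2C\lambda^2t}\|u\|^2 .
\]
Choose $\lambda=\min\{\lambda_0,R/(4Ct)\}$. \qed

The operator $A_{\Lambda_{2R}}$ is a product of $2d$ commuting half-space projections. So if $u$ depends only on $\Lambda_R$,
\begin{equation}\label{eq:box}
\|(1-A_{\Lambda_{2R}})P_tu\|^2\le2d\,e^{-c\min\{R^2/t,R\}}\|u\|^2 .
\end{equation}

\section{Permutations of a segment}

Let $I$ be a segment of $m$ consecutive sites in a coordinate direction. Let $\cD_I$ be the Dirichlet form of its bonds, and $\Pi_I$ the average over the permutations of $I$. The usual moving particle argument (see \cite{KL}) carries an energy $a$ along $I$ at a cost of $(1+a)^q$ per bond, which would lose a power of $\log m$. We move packets of size $h\le1$ instead.

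Let $\mathbf 1_x$ be the configuration with unit energy at $x$ and zero elsewhere, and put
\[
T^h_{x,y}u(\E)=u(\E+h\mathbf 1_y)-u(\E+h\mathbf 1_x).
\]
By (A1), $\nu(a)\le C\nu(a+h)$ for $0\le h\le1$. Hence
\begin{equation}\label{eq:shift}
\av{|F|(\E+h\mathbf 1_x+h'\mathbf 1_y)}\le C\av{|F|},\qquad 0\le h,h'\le1 .
\end{equation}
For $\bb=(x,y)$ define
\[
\cM^h_\bb F(\E)=\frac1h\int_0^hF\big(\E+(h-r)\mathbf 1_x+r\mathbf 1_y\big)\frac{\nu(\E_x+h-r)\nu(\E_y+r)}{\nu(\E_x)\nu(\E_y)}\,dr .
\]
This is a positive contraction of $L^1(\mu)$. Finally, set
\begin{align*}
X^h_I(u)&=\frac1{m^4}\sum_{x,y\in I}(1+\E_x+\E_y)^2|T^h_{x,y}u|^2,\\
M^h_I(u)&=\frac1m\sum_{\bb\subset I}\cM^h_\bb\big[\gamma_\bb^2(\partial_\bb u)^2\big].
\end{align*}

\begin{lem}\label{lem:perm}
There are $\eta\in(0,\frac12]$ and events $\cG_I$ such that, for $u\in\cC$,
\begin{equation}\label{eq:perm1}
\|u-\Pi_Iu\|^2\le Cm^3\int_0^1\av{1_{\cG_I}X^h_I(u)}\,dh+Ce^{-m^\eta}\|u\|_4^2 ,
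\end{equation}
and, almost surely on $\cG_I$,
\begin{equation}\label{eq:perm2}
m^{-2}\max_{x,y\in I}|T^h_{x,y}u|^2\le CM^h_I(u),\qquad X^h_I(u)\le CM^h_I(u).
\end{equation}
Consequently, for every $u\in L^4$ in the domain of $\cD$,
\begin{equation}\label{eq:poinc}
\|u-\Pi_Iu\|^2\le Cm^2\cD_I(u)+Ce^{-m^\eta}\|u\|_4^2 .
\end{equation}
\end{lem}

\begin{proof}
\emph{Reduction to pairs.} The random transposition walk on $m$ objects, with rate $1/m$ for each pair, has spectral gap $1$ \cite{DS}. Therefore
\[
\|u-\Pi_Iu\|^2\le\frac1m\sum_{x,y\in I}\|\sigma_{x,y}u-u\|^2 .
\]
Let $H_{x,y}=\av{1_{\E_x+\E_y\ge1}|\sigma_{x,y}u-u|^2}$. If $z\ne x,y$, the values at $x$ and $y$ can be exchanged by three transpositions, each of which moves the value initially at $z$. So
\[
\av{1_{\E_z\ge1}|\sigma_{x,y}u-u|^2}\le3(H_{x,z}+H_{x,y}+H_{y,z}).
\]
Outside an event of probability $e^{-cm}$, at least $cm$ sites of $I$ have energy at least $1$. When $\E_x+\E_y<1$, these sites differ from $x$ and $y$. Averaging over $z$, and using the Schwarz inequality on the exceptional event, we get
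\begin{equation}\label{eq:H}
\|u-\Pi_Iu\|^2\le\frac Cm\sum_{x,y\in I}H_{x,y}+Ce^{-cm}\|u\|_4^2 .
\end{equation}

\emph{Reduction to packets.} Fix $s=\E_x+\E_y\ge1$ and the other energies, and regard $u$ as a function $v$ of $b=\E_y$. The weight $\nu(b)\nu(s-b)$ is comparable to $e^{-\beta s}\varpi(b)$, where $\varpi(b)=(b(s-b))^{\delta-1}$. By symmetry,
\[
\int_0^s|v(b)-v(s-b)|^2\varpi(b)\,db\le\frac8s\int_0^s\int_{s/4}^{3s/4}|v(b)-v(b')|^2\varpi(b)\,db'\,db .
\]
Cut the interval between $b$ and $b'$ into $n=\lceil s\rceil$ intervals $[z_j,z_j+h]$ of equal length $h\le1$. Then $z_j(s-z_j-h)\ge b(s-b)/4$. On each of the regions $b<b'$ and $b>b'$, the map $(b,b')\mapsto(z_j,h)$ is affine with Jacobian $1/n$. By the Schwarz inequality, the right side is thus at most
\[
\frac{Cn^3}s\int_0^1\int_0^{s-h}|v(z+h)-v(z)|^2\big(z(s-h-z)\big)^{\delta-1}dz\,dh .
\]
The increment here is $T^h_{x,y}u$, evaluated at the energies $(s-h-z,z)$. Multiplying by $e^{-\beta s}$ and integrating in the remaining variables gives
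\begin{equation}\label{eq:H2}
H_{x,y}\le C\int_0^1\av{(1+\E_x+\E_y)^2|T^h_{x,y}u|^2}\,dh .
\end{equation}

Let $\cG_I$ be the event that $\sum_{x\in I}(1+\E_x)^{q+2}$ is at most twice its mean. Truncating the energies at $m^{1/(4q+8)}$ and using Hoeffding's inequality gives $\mu(\cG_I^c)\le Ce^{-m^c}$. By H\"older's inequality and \eqref{eq:shift}, the complement $\cG_I^c$ contributes at most $C\mu(\cG_I^c)^{1/4}\|u\|_4^2$ to \eqref{eq:H2}. With \eqref{eq:H}, this proves \eqref{eq:perm1}.

\emph{Transport of one packet.} Let $\bb=(x,y)$, $a=\E_x$ and $b=\E_y$. Then $T^h_\bb u$ is the integral of $\partial_\bb u$ along the path that defines $\cM_\bb^h$. The Schwarz inequality, (A1) and (A2) give
\[
|T^h_\bb u|^2\le CW_\bb\,\cM_\bb^h\big[\gamma_\bb^2(\partial_\bb u)^2\big]\cdot h\int_0^h\frac{a^{\delta-1}b^{\delta-1}\,dr}{(a+h-r)^\delta(b+r)^\delta}.
\]
For $r\le h/2$ we have $a^{\delta-1}(a+h-r)^{-\delta}\le2/h$. Also $\int_0^\infty b^{\delta-1}(b+r)^{-\delta}dr=1/(\delta-1)$. The range $r\ge h/2$ is symmetric. So the last factor is at most $4/(\delta-1)$, uniformly in $a,b,h$.

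For general $x,y\in I$, the increment $T^h_{x,y}u$ is the sum of $T^h_\bb u$ over the bonds from $x$ to $y$. On $\cG_I$ we have $\sum_{\bb\subset I}W_\bb\le Cm$ and $\sum_{x,y}(1+\E_x+\E_y)^2\le Cm^2$. The Schwarz inequality now gives \eqref{eq:perm2}.

Since $\av{M^h_I(u)}\le\cD_I(u)/m$, we obtain \eqref{eq:poinc} on $\cC$. For general $u$, approximate it in the form norm by $u_n\in\cC$, and apply \eqref{eq:poinc} to $u_n$ truncated at level $K$. Truncation does not increase $\cD_I$. Let $n\to\infty$, and then $K\to\infty$.
\end{proof}

We shall use the following remark twice. If a permutation $\sigma$ only rearranges each of the disjoint segments $I_1,I_2,\dots$, then
\begin{equation}\label{eq:lines}
\|\sigma u-u\|^2\le4\Big\|u-\prod_i\Pi_{I_i}u\Big\|^2\le4\sum_i\|u-\Pi_{I_i}u\|^2 ,
\end{equation}
because the $\Pi_{I_i}$ are commuting orthogonal projections.

\section{High frequencies}

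\begin{lem}\label{lem:trans}
For integers $1\le n\le m\le R$, and $u\in L^4$ in the domain of $\cD$,
\[
\|\tau_{ne_1}u-u\|^2\le CRm\,\cD(u)+CR^{d+1}e^{-m^\eta}\|u\|_4^2+C\|u-A_{\Lambda_R}u\|^2 .
\]
\end{lem}

\begin{proof}
Let $N=\lceil(2R+1)/m\rceil$. On each line parallel to $e_1$ that meets $\Lambda_R$, take the $Nm+n$ sites starting from $x_1=-R$. Let $\sigma$ shift these sites cyclically by $n$, on all the lines at once. It agrees with $\tau_{ne_1}$ on functions of the energies in $\Lambda_R$. Hence
\[
\|\tau_{ne_1}u-u\|\le\|\sigma u-u\|+2\|u-A_{\Lambda_R}u\| .
\]
Number the sites of each line from $1$. Then $\sigma$ is the product of the $N$ cyclic shifts $\sigma_j$ by $n$ of the windows $[(j-1)m+1,jm+n]$, taken in decreasing order of $j$. Permutations are isometries, so $\|\sigma u-u\|^2\le N\sum_j\|\sigma_ju-u\|^2$. Apply \eqref{eq:lines} and \eqref{eq:poinc}. Each bond belongs to at most two windows, and $Nm^2\le4Rm$.
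\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:high}]
We may assume that $|k_1|=|k|_\infty$. Put $K=|k_1|\sqrt t\le\pi\sqrt t$ and $\ell=\lfloor\sqrt t\rfloor$, and consider the wave packet
\[
u_0=|\Lambda_\ell|^{-1/2}\sum_{x\in\Lambda_\ell}e^{ik\cdot x}\tau_xf .
\]
It satisfies $\|u_0\|\le C$ and $\|u_0\|_4^2\le Ct^{d/2}$. Our inequalities apply to complex functions through their real and imaginary parts. For $B=\tau_{ne_1}-1$ and any integer $N\ge0$,
\begin{equation}\label{eq:fejer}
\|B^NP_{t/2}u_0\|^2=\int_{[-\pi,\pi]^d}|e^{ink_1'}-1|^{2N}\,\Phi(k'-k)\,\hat S_{f,f}(k',t)\,\frac{dk'}{(2\pi)^d}.
\end{equation}
Here $\Phi(k)=|\Lambda_\ell|^{-1}|\sum_{x\in\Lambda_\ell}e^{ik\cdot x}|^2$ is at least $ct^{d/2}$ for $|k|_\infty\le t^{-1/2}$. Taking $N=0$ proves the proposition for bounded $K$.

For large $K$ choose
\[
n=\lfloor\pi/|k_1|\rfloor,\quad m=\lceil\pi\sqrt{t/K}\rceil,\quad R=\lceil K^{1/8}\sqrt t\rceil,\quad N=\lceil K^{\eta/4}\rceil,\quad T=\frac t{2N}.
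\]
Then $n\le m\le R$ and $m\ge t^{1/4}$. Also $n|k_1|\in(\pi/2,\pi]$ and $nt^{-1/2}\le\pi/K$. So $|e^{ink_1'}-1|\ge1$ whenever $|k'-k|_\infty\le t^{-1/2}$, and it suffices to bound the left side of \eqref{eq:fejer}.

Put $v_j=B^jP_{jT}u_0$, so that $v_{j+1}=BP_Tv_j$. For $j\le N$ and $K$ large, $B^ju_0$ depends only on $\Lambda_R$. Its $L^2$ and $L^4$ norms are at most $2^j$ times those of $u_0$. For $j<N$, apply Lemma \ref{lem:trans} with radius $2R$ to $P_Tv_j=P_{(j+1)T}B^ju_0$. Using \eqref{eq:box} and $\cD(P_Tv_j)\le\|v_j\|^2/T$, we get
\[
\|v_{j+1}\|^2\le C\frac{Rm}T\|v_j\|^2+C4^j\Big(R^{d+1}t^{d/2}e^{-m^\eta}+e^{-c\min\{R^2/t,R\}}\Big).
\]
The first coefficient is $O(K^{-3/8+\eta/4})$, hence at most $e^{-1}$ for large $K$. Since $K\le\pi\sqrt t$ and $\eta\le\frac12$, the bracket is at most $Ce^{-cK^{\eta/2}}$. Therefore
\[
\|v_N\|^2\le Ce^{-N}+C4^Ne^{-cK^{\eta/2}}\le Ce^{-K^{\eta/4}} .
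\]
As $v_N=B^NP_{t/2}u_0$, this proves the proposition with $\theta=\eta/4$.
\end{proof}

\section{The variational formula and the diffusive limit}

A \emph{form} is a family of functions $\xi_{x,y}=-\xi_{y,x}$, indexed by oriented bonds, such that $\xi_{x+z,y+z}=\tau_z\xi_{x,y}$ and $\|\xi_\bb\|_\bb<\infty$. Forms make up a Hilbert space with scalar product
\[
(\xi,\zeta)=\sum_{i=1}^d\av{\gamma^2_{0,e_i}\xi_{0,e_i}\zeta_{0,e_i}} .
\]
Let $\mathfrak h_e$ be the closure of the exact forms $\partial\Gamma_f$, $f\in\cC$. We call $\xi$ \emph{closed} if, for every finite set $B$ of bonds, $(\xi_\bb)_{\bb\in B}$ lies in the closure of the subspace $\{(\partial_\bb F)_{\bb\in B}:F\in\cC\}$ for the norms $\|\cdot\|_\bb$. The weak and strong closures of this subspace coincide. The forms $\iota^j_{x,y}=y_j-x_j$ are closed. Let $\omega^j$ be the element of least norm in $\iota^j+\mathfrak h_e$. By \eqref{eq:kappa} and lattice symmetry, $(\omega^j,\iota^j)=(\omega^j,\omega^j)=\kappa$.

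Let $\vartheta$ be the reflection $x_1\mapsto-x_1$, acting on forms by $(\vartheta\xi)_{x,y}=\vartheta(\xi_{\vartheta x,\vartheta y})$. Since $\gamma$ is symmetric, this is an isometry. It preserves both closed and exact forms. We call $\xi$ \emph{odd} if $\vartheta\xi=-\xi$. The form $\iota^1$ is odd, and so is $\omega^1$, by uniqueness of the minimizer. In Section \ref{sec:closed} we prove the following.

\begin{prop}\label{prop:closed}
Every odd closed form belongs to $\bR\iota^1+\mathfrak h_e$.
\end{prop}

To express energy differences in terms of forms, define
\[
\rho(a,b)=\frac1{\nu(a)\nu(b)}\int_0^{\min\{a,b\}}(a+b-2r)\,\nu(r)\,\nu(a+b-r)\,dr ,
\]
and $\rho_{x,y}=\rho(\E_x,\E_y)$. The function $\rho$ is symmetric, and $0\le\rho\le Cab$ by (A1). Thus $\av{\rho_\bb^2\gamma_\bb^{-2}}<\infty$. Integrating by parts at fixed $\E_x+\E_y$ gives
\begin{equation}\label{eq:rho}
\av{\rho_{x,y}\,\partial_{x,y}u}=\av{(\E_y-\E_x)u}
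\end{equation}
on $\cC$, and hence on the domain of $\cD$. In particular $\av{\rho_\bb}=\chi$.

We claim that, for every closed form $\xi$,
\begin{equation}\label{eq:slope}
(\omega^j,\xi)=D\av{\rho_{0,e_j}\xi_{0,e_j}} .
\end{equation}
By symmetry we may take $j=1$. Both sides are continuous in $\xi$, and both change sign when $\xi$ is replaced by $\vartheta\xi$. So we may assume that $\xi$ is odd. Both sides vanish on $\mathfrak h_e$: the right one by \eqref{eq:rho} and translation invariance. Both equal $\kappa$ at $\iota^1$. The claim follows from Proposition \ref{prop:closed}.

\begin{proof}[Proof of Proposition \ref{prop:fourier}]
We have $\cD(V_\ve)\le C\ve^2$. Define a form $\xi^\ve$ by
\[
\xi^\ve_{0,e_i}=\ve^{d/2-1}\sum_xw(\ve x)\,\tau_{-x}\partial_{x,x+e_i}V_\ve .
\]
These forms are bounded, by the Schwarz inequality. By \eqref{eq:rho}, the expression in the proposition equals $(\iota^j,\xi^\ve)-D\av{\rho_{0,e_j}\xi^\ve_{0,e_j}}$. Let $\xi$ be a weak limit point of $\xi^\ve$.

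The function $F^\ve=\ve^{d/2-1}\sum_xw(\ve x)\tau_{-x}V_\ve$ lies in the domain of $\cD$. Since $w$ is smooth, $\|\partial_\bb F^\ve-\xi^\ve_\bb\|_\bb=O(\ve)$ for each fixed bond. Hence $\xi$ is closed.

For centered $f\in\cC$, the smoothness of $w$ also gives
\[
(\partial\Gamma_f,\xi^\ve)=\ve^{-1}\cD(Y_\ve^f(w),V_\ve)+O(\ve)=-\ve^{-1}\av{Y_\ve^f(w)\,LV_\ve}+O(\ve)=O(\ve).
\]
Thus $\xi$ is orthogonal to $\mathfrak h_e$, and $(\iota^j,\xi)=(\omega^j,\xi)$. Now apply \eqref{eq:slope}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weak} for the energy]
For $\lambda>0$, the family $V_\ve=(\lambda-\ve^{-2}L)^{-1}Y_\ve(\phi)$ satisfies the hypothesis of Proposition \ref{prop:fourier}. Apply that proposition with $w=\partial_j\psi$, and sum by parts. This gives
\[
\ve^{-2}\cD(V_\ve,Y_\ve(\psi))=-D\av{V_\ve Y_\ve(\Delta\psi)}+o(1).
\]
The resolvent equation then yields $\av{V_\ve Y_\ve(\lambda\psi-D\Delta\psi)}\to\chi\int\phi\psi$. The functions $\lambda\psi-D\Delta\psi$ are dense in $L^2(\bR^d)$, and $\|Y_\ve(\psi)\|^2\to\chi\int\psi^2$. Hence
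\[
\av{Y_\ve(\phi)\,(\lambda-\ve^{-2}L)^{-1}Y_\ve(\phi)}\to\chi\int\phi\,(\lambda-D\Delta)^{-1}\phi .
\]
The functions $s\mapsto(\lambda+s)^{-1}$ span a dense subspace of $C_0([0,\infty))$. By the spectral theorem, the same convergence therefore holds for $s\mapsto e^{-s}$. Polarization completes the proof.
\end{proof}

\section{Closed forms}\label{sec:closed}

We prove Proposition \ref{prop:closed}. As in \cite{Va,LOS}, we integrate the form in a box and average the translates of its potential. The difference is that an odd potential has zero average over permutations, so Lemma \ref{lem:perm} can be used in place of a spectral gap.

Let $\xi$ be odd and closed. Note that $\|\cdot\|_1\le C\|\cdot\|_\bb$, since $\av{\gamma_\bb^{-2}}<\infty$. Subtracting a multiple of $\iota^1$, we may assume that $\av{\xi_{0,e_1}}=0$. We show that then $\xi\in\mathfrak h_e$. All limits below are as $\ell\to\infty$.

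Choose $F\in\cC$ with $\sum_{\bb\subset\Lambda_\ell}\|\partial_\bb F-\xi_\bb\|_\bb^2\le1/\ell$, and put $G=\frac12A_{\Lambda_\ell}(F-\vartheta F)$. Then $\vartheta G=-G$ and, for $\bb\subset\Lambda_\ell$,
\begin{equation}\label{eq:G}
\partial_\bb G=A_{\Lambda_\ell}\xi_\bb+\zeta_\bb,\qquad \sum_{\bb\subset\Lambda_\ell}\|\zeta_\bb\|_\bb^2\le1/\ell .
\end{equation}
Let $K=\ell^{1+d/2}$ and $\tilde G=\max\{-K,\min\{G,K\}\}$. The function $\tilde G$ is also odd.

\emph{The potential is small.} Let $I$ be one of the segments of length $m=2\ell+1$ that cross $\Lambda_\ell$ in the direction $e_1$. The estimates that follow are uniform in $I$. For $x,y\in I$,
\[
T^h_{x,y}G=\int_0^h(\partial_{x,y}G)(\E+(h-r)\mathbf 1_x+r\mathbf 1_y)\,dr ,
\]
and $\partial_{x,y}G$ is the sum of $\partial_\bb G$ over the bonds from $x$ to $y$. By \eqref{eq:shift}, \eqref{eq:G} and the $L^1$ ergodic theorem for $\tau_{e_1}$,
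\begin{equation}\label{eq:L1}
\max_{x,y\in I}\|T^h_{x,y}G\|_1=o(m).
\end{equation}

Fix $h$ and write $M=M_I^h(G)$. For $\bb\subset I$,
\[
\cM^h_\bb[\gamma_\bb^2(\partial_\bb G)^2]\le2A_{\Lambda_\ell}\cM^h_\bb[\gamma_\bb^2\xi_\bb^2]+2\cM_\bb^h[\gamma_\bb^2\zeta_\bb^2].
\]
The first terms are conditional expectations of translates of a single integrable function, so they are uniformly integrable. The second terms tend to $0$ in $L^1$. Hence $\limsup_\ell\av{M1_{M>B}}\to0$ as $B\to\infty$.

On $\cG_I\cap\{M\le B\}$, \eqref{eq:perm2} gives $(|T^h_{x,y}G|/m)^2\le CB^{3/4}(|T^h_{x,y}G|/m)^{1/2}$. Using \eqref{eq:perm2} also on $\{M>B\}$, and then the Schwarz inequality, we obtain
\[
\av{1_{\cG_I}X_I^h(G)}\le C\av{M1_{M>B}}+CB^{3/4}\max_{x,y\in I}\big(\|T^h_{x,y}G\|_1/m\big)^{1/2}.
\]
By \eqref{eq:L1}, the left side tends to $0$. It is also at most $C\av M\le C$, uniformly in $h$. So its integral in $h$ tends to $0$.

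Since $|T^h_{x,y}\tilde G|\le|T^h_{x,y}G|$ and $\|\tilde G\|_4\le K$, \eqref{eq:perm1} gives $\|\tilde G-\Pi_I\tilde G\|^2=o(\ell^3)$. The reflection rearranges each of the $m^{d-1}$ segments $I$. By \eqref{eq:lines},
\begin{equation}\label{eq:small}
\|\tilde G\|^2=\tfrac14\|\tilde G-\vartheta\tilde G\|^2=o(\ell^{d+2}).
\end{equation}
In particular $\mu(|G|\ge K)\to0$.

\emph{The exact form.} Martingale increments are orthogonal. So by \eqref{eq:small} there is an integer $r\in[\ell/2,\ell)$ with $\|(A_{\Lambda_{r+1}}-A_{\Lambda_r})\tilde G\|^2=o(\ell^{d+1})$. Also $\cD_\bb(\tilde G)\le\cD_\bb(G)\le C$ for each $\bb\subset\Lambda_\ell$. Lemma \ref{lem:bdry} therefore gives $\cD_{\partial\Lambda_r}(A_{\Lambda_r}\tilde G)=o(\ell^{d+1})$.

Put $f=|\Lambda_r|^{-1}A_{\Lambda_r}\tilde G\in\cC$. Then
\[
\partial_{0,e_i}\Gamma_f=\frac1{|\Lambda_r|}\sum_x\tau_{-x}\,\partial_{x,x+e_i}A_{\Lambda_r}\tilde G .
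\]
There are $O(\ell^{d-1})$ boundary bonds in this sum. Their total contribution has squared norm at most $C\ell^{-2d}\,\ell^{d-1}\,o(\ell^{d+1})=o(1)$.

For $\bb\subset\Lambda_r$ we have $\partial_\bb\tilde G=1_{|G|<K}\partial_\bb G$ almost surely. So
\[
\|\partial_\bb A_{\Lambda_r}\tilde G-\xi_\bb\|_\bb\le\|1_{|G|\ge K}A_{\Lambda_\ell}\xi_\bb\|_\bb+\|\zeta_\bb\|_\bb+\|A_{\Lambda_r}\xi_\bb-\xi_\bb\|_\bb .
\]
The first term tends to $0$ uniformly in $\bb$, by uniform integrability and $\mu(|G|\ge K)\to0$. So does the second, by \eqref{eq:G}. The third is bounded, and by martingale convergence it tends to $0$ uniformly over the bonds at distance at least $\sqrt\ell$ from the boundary. The number of these bonds in each direction is $(1-o(1))|\Lambda_r|$. Hence $\partial\Gamma_f\to\xi$. \qed

\section{Proof of the Boltzmann-Gibbs principle}

It remains to extend Proposition \ref{prop:weak} from the energy to local $f,g\in L^2$. Let $[f,g]=\sum_x\av{f;\tau_xg}$, so that $\|Y_\ve^f(\phi)\|^2\to[f,f]\int\phi^2$. Let $\mathcal N$ be the span of the functions $v-\bE_\bb v$, where $v$ is bounded and local and $\bb$ is a bond. By \eqref{eq:P2},
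\[
|\av{(v-\bE_\bb v)V}|\le C\|v\|_\infty\cD_\bb(V)^{1/2} .
\]
Therefore $|\av{Y^n_\ve(\phi)V}|\le C\cD(V)^{1/2}$ for each $n\in\mathcal N$. For $V=P_{\ve^{-2}}Y_\ve^g(\psi)$, this is $O(\ve)$. As $P_t$ is a symmetric contraction, it is enough to prove that $f-\av f'(\E_0-\bar e)$ lies in the closure of $\mathcal N$ for $[\cdot,\cdot]$. This function is orthogonal to $\E_0$. So we must show that only multiples of $\E_0$ are orthogonal to $\mathcal N$ in the completion.

We use the Hoeffding decomposition \cite{ES} $f=\sum_Af_A$. Here $A$ runs over finite nonempty sets of sites, and $f_A$ depends only on the energies in $A$ and has zero mean in each of them. The map $f\mapsto F=(\sum_x(\tau_xf)_A)_A$ is an isometry into the Hilbert space of translation covariant families $(F_A)$ of such components. The squared norm of this space is $\sum\|F_A\|^2$, summed over the sets $A$ modulo translations. If $v$ depends only on a box $\Lambda$, the scalar product of $F$ with $v$ is $\av{F^\Lambda v}$, where $F^\Lambda=\sum_{A\subset\Lambda}F_A$.

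Suppose that $F$ is orthogonal to $\mathcal N$. Then $F^\Lambda=\bE_\bb F^\Lambda$ for every box $\Lambda$ and every $\bb\subset\Lambda$. In particular $F^\Lambda$ is invariant under permutations of $\Lambda$, so $\|F_A\|$ depends only on $|A|$. Each cardinality greater than one has infinitely many translation classes, and hence $F_A=0$ for $|A|\ge2$. Write $F_{\{x\}}=h(\E_x)$. Then $h(a)+h(b)$ is almost everywhere a function of $a+b$. Thus $h'(a)=h'(b)$ in the sense of distributions, and $h$ is a multiple of $a-\bar e$. This completes the proof of Proposition \ref{prop:weak}, and of both theorems. \qed

\end{document}
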